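\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Effective Finiteness of Pseudo-Anosov Flows on Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that lists all Anosov and pseudo-Anosov flows on a closed orientable hyperbolic 3-manifold. In particular, it is decidable whether such a manifold carries an Anosov flow, and whether it carries a pseudo-Anosov flow.
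\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show how to find all of the pseudo-Anosov flows on a closed orientable hyperbolic 3-manifold $M$. Anosov flows count as pseudo-Anosov flows without singular orbits. The algorithm comes from an a priori estimate: every flow on $M$ has a combinatorial description whose size is at most a computable function of the size of a triangulation of $M$. The proofs use normal surfaces, branched surfaces and one-dimensional dynamics.

The Finiteness Conjecture predicts that a closed 3-manifold carries finitely many transitive pseudo-Anosov flows up to orbit equivalence. Barthelm\'e--Bowden--Mann \cite{BM24} proved it for Reeb Anosov flows. For atoroidal manifolds, Li \cite{Li} showed that there are finitely many possible singular orbits and degeneracy curves, and Barthelm\'e--Tsang--Zung \cite{BTZ} used this to treat flows without perfect fits. For hyperbolic manifolds, Bowden--Colin \cite{BC} proved the conjecture for Anosov flows and for flows whose singular orbits have atoroidal complement, and Gabai--Li \cite{GL} proved it for all pseudo-Anosov flows.

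These theorems do not say what the flows are, or whether there are any. A flow that exists can be found by enumeration, but finiteness does not tell us when to stop looking. Nonexistence has been established through obstructions that apply to particular manifolds \cite{RSS,Sch,Hall26}. Agol--Li \cite{AL} gave algorithms to detect essential laminations and Reebless foliations, and Li \cite[\S5]{Li} asks for algorithms that generate and recognize the links of singular orbits. We give an algorithm for the flows themselves.

\begin{mainthm}\label{A}
There is an algorithm that takes a triangulation of a closed orientable hyperbolic 3-manifold $M$ and returns a finite list of pseudo-Anosov flows on $M$ containing a representative of every orbit equivalence class. In particular, one can decide whether $M$ carries an Anosov flow, whether it carries a pseudo-Anosov flow, and whether a given link is the singular set of such a flow.
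\end{mainthm}

The flows are given by \emph{veering presentations}. Such a presentation consists of the veering triangulation of the complement of a link of closed orbits, together with the meridians of the link; see Section \ref{sec:prelim}. The list may contain repetitions. Theorem \ref{A} follows from a stronger statement.

\begin{mainthm}\label{B}
There is a computable function $\Phi$ with the following property. Let $\tau$ be a triangulation of a closed orientable hyperbolic 3-manifold $M$ with $t$ tetrahedra. Let $\varphi$ be a pseudo-Anosov flow on $M$, and let $C\subset\tau^1$ be a possibly empty union of closed orbits. Then $\varphi$ has a veering presentation of size at most $\Phi(t)$ whose link contains $C$.
\end{mainthm}

Our proof does not use the finiteness theorems above, so it also gives a new proof of the theorem of Gabai--Li. The link $C$ allows us to pass to cusped manifolds.

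\begin{corollary}\label{cor:veering}
There is an algorithm that lists all transverse veering triangulations of a given orientable cusped hyperbolic 3-manifold, up to isomorphism. In particular, their existence is decidable.
\end{corollary}

We make no claim of efficiency. The function $\Phi$ is defined by searches which we prove to terminate.

\subsection*{Idea of the proof}
We first carry the stable foliation by a branched surface of bounded size. The normalization process of Brittenham \cite{Br}, analyzed by Gabai \cite{Ga}, need not terminate. We stop it at a late stage and retriangulate around the places where it is still moving. As in \cite{Li}, the bound comes from the few pieces of each tetrahedron that are not products.

The flow may still spiral for an uncontrolled time inside this branched surface. We remove the spiraling by sliding complementary regions through the leaf space until each one is attached to a periodic leaf.

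The main step is to recover the flow from the branched surface. In each stable leaf, all orbits run toward one ideal point $\xi$. A ray along which holonomy contracts cannot end at $\xi$. We show that such rays are dense at a computable scale, so they trap $\xi$ and force it to vary slowly from leaf to leaf. This is a uniform version of Thurston's leaf pocket theorem \cite{CD}. Moving toward $\xi$ then defines a Markov map with boundedly many states, and its short periodic orbits form the link that we drill.

We borrow three further ideas. The search through splittings is from Agol--Li \cite{AL}. An Euler characteristic obstruction and the persistence of holonomy are used by Gabai--Li \cite[\S3]{GL} to find a closed orbit common to infinitely many flows. The contraction argument in Lemma \ref{lem:horseshoe} is close to that of Malicet--Militon \cite{MM}.

\subsection*{Outline of the paper}
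Section \ref{sec:prelim} collects background. We build the branched surface in Section \ref{sec:carrier} and study slides in Section \ref{sec:slide}. Sections \ref{sec:leaves} and \ref{sec:markers} control the leaves and the direction of the flow. We prove Theorems \ref{A} and \ref{B} in Section \ref{sec:proof}, and end with some questions.

\section{Preliminaries}\label{sec:prelim}

Fix $M,\tau,t,\varphi,C$ as in Theorem \ref{B}, and put $G=\pi_1(M)$. After subdividing, we assume that $\tau$ is simplicial. Tildes denote lifts to the universal cover.

\subsection{Pseudo-Anosov Flows}
Let $\F$ be the singular weak stable foliation and $\Orb$ the orbit space of the lifted flow. Splitting $\F$ along a finite nonempty set of leaves that includes the singular ones gives a lamination $\Lambda$. We use the following standard facts; see \cite{BMbook}, \cite[\S6.6]{Cal} and \cite{Mos}.
\begin{enumerate}
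\item The flow is transitive, and $\Lambda$ is a minimal, nowhere dense essential lamination. Its complementary regions are $I$-bundles and ideal polygon bundles over the circle.
\item Leaves of $\wt\Lambda$ are properly embedded planes. Countably many have nontrivial stabilizer. Such a stabilizer is cyclic and preserves a lifted closed orbit in the leaf.
\item Each leaf $\ell$ of $\wt\Lambda$ is quasi-isometric to $\HH^2$. Its orbits are quasigeodesics with a common forward endpoint $\xi$, and every other ideal point is the backward endpoint of exactly one orbit. We identify an orbit with its backward endpoint. The constants here depend on $\varphi$.
\item Two disjoint unstable arcs in $\Orb$ that cross the same interval of stable leaves are the sides of a product rectangle.
\end{enumerate}

A \emph{gap} of an arc transverse to $\Lambda$ is a segment between consecutive points of $\Lambda$. It is \emph{efficient} if the ends of a lift lie on two leaves coming from opposite sides of one leaf or half-leaf of $\wt\F$. An arc is efficient if all its gaps are. A lifted efficient arc meets each leaf at most once \cite{GO}. Short gaps are efficient, so the intersection of $\Lambda$ with a transverse arc divides into finitely many efficient \emph{pieces}.

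\subsection{Veering Triangulations}
Let $L$ be a nonempty finite set of closed orbits containing the singular ones, and let $\wt L\subset\Orb$ be the set of their lifts. A \emph{perfect fit rectangle} is a properly embedded copy of $[0,1]^2\setminus\{(1,1)\}$ in $\Orb$, with horizontal segments stable and vertical segments unstable. The flow has \emph{no perfect fits relative to $L$} if the interior of every such rectangle meets $\wt L$. An \emph{edge rectangle} is a compact rectangle with two opposite corners in $\wt L$ and no point of $\wt L$ in its interior.

\begin{theorem}[Agol--Gu\'eritaud, Schleimer--Segerman; see {\cite[\S4]{LMT}, \cite[Theorem 5.1]{AT}, \cite[Chapter 2]{Ts}}]\label{thm:corr}
If $\varphi$ has no perfect fits relative to $L$, then $M\setminus L$ is hyperbolic and has a transverse veering triangulation $\V$ whose edges correspond to the $G$-orbits of edge rectangles. Conversely, a transverse veering triangulation, with a slope on each cusp meeting the ladderpole curves at least twice, determines a pseudo-Anosov flow on the Dehn filling with no perfect fits relative to the cores. The intersection numbers are the numbers of prongs. The two constructions are inverse up to orbit equivalence.
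\end{theorem}

We call $\V$, together with the meridians of $L$, a \emph{veering presentation} of $\varphi$. Its \emph{size} is the number of tetrahedra plus the total length of the meridians in the cusp triangulations.

\subsection{Computable Bounds}
A quantity is \emph{bounded} if it is at most a computable function of $t$. In particular, the bound does not depend on $\varphi$.

There are finitely many triangulations of a given size. Homeomorphism of compact orientable 3-manifolds is decidable, and hyperbolic structures can be computed \cite{Ku,Man,Mat,La2}. Thus any triangulation of $M$ of bounded size gives a metric on $\wt M$ that is equivariantly quasi-isometric to $\HH^3$ with bounded constants, and we have a computable lower bound on translation lengths. This has the following consequence.
\begin{itemize}
\item[(Q)] If $a$ is an edge loop of bounded length that is nontrivial in $G$, then the ray $a^\infty$ lifts to a quasigeodesic with bounded constants. If $a,b$ are two such loops at one vertex with no common positive power in $G$, the same is true of the union of the rays $a^\infty$ and $b^\infty$.
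\end{itemize}

Let $B$ be a triangulated branched surface. The splittings of $B$ out to a given combinatorial radius are finite in number and can be listed, and an infinite nested sequence of them defines a lamination fully carried by $B$ \cite[\S3]{AL}. They form a locally finite tree, the \emph{splitting tree}. Suppose that every infinite branch contains a vertex with some decidable property. By K\"onig's lemma, a search then finds a depth by which every branch has either ended or reached such a vertex. If this applies to all branched surfaces of bounded size satisfying some decidable hypotheses, the depth is bounded.

\section{Bounded Branched Surfaces}\label{sec:carrier}

\begin{definition}
A \emph{plate} is either a compact connected subsurface of a leaf of $\F$ missing the singular orbits, or a compact connected neighborhood of a singular orbit in its leaf. It is \emph{anchored} if it contains a loop that is nontrivial in $G$, and is a \emph{bubble} otherwise.

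A \emph{carrier} is a finite disjoint union $Z$ of plates containing the singular orbits, together with a one-dimensional foliation $\I$ transverse to $\F$, such that splitting $M$ open along $Z$ turns $\I$ into the interval fibration of a neighborhood $N(B)$ of a branched surface $B$. We require an anchored plate in the leaf of each component of $C$. The \emph{size} of the carrier is the least number of tetrahedra in a triangulation of $M$ having $B$ as a subcomplex.
\end{definition}

We allow nongeneric branching. Triangles of $B$ lift to the leaves, and adding boundedly many of them to $Z$ keeps the size bounded. When a union of plates and triangles fails to be a surface, we pass to a thin regular neighborhood.

\begin{proposition}\label{prop:carrier}
The flow $\varphi$ has a carrier of bounded size.
\end{proposition}

We will twice cut along a surface with bounded boundary but uncontrolled area. Most of the resulting pieces fit together into an $I$-bundle, the parallelity bundle of \cite{La1}. The next lemma retriangulates it.

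\begin{lemma}\label{lem:recell}
Suppose that $M$ has a triangulation of bounded size and is a union $E\cup P\cup V$ of sets with disjoint interiors, where:
\begin{enumerate}
\item $E$ is a cell complex of bounded size, each cell of which lies in a tetrahedron;
\item $P$ is an $I$-bundle over a compact surface $S$ without closed components, each fiber lies in a tetrahedron, and $P\cap E$ is the vertical boundary of $P$ and a union of vertical cells of $E$;
\item $V$ is a disjoint union of balls and $\pi_1$-injective solid tori, meeting $E$ in a subcomplex and $P$ in its horizontal boundary;
\item each component of this horizontal boundary lies in a disk of $\partial V$, or in an annulus of $\partial V$ that is $\pi_1$-injective in $M$.
\end{enumerate}
Then $M$ has a cell decomposition of bounded size in which $V$ is a subcomplex, $P$ is a union of prisms, and every edge not in $V$ is an edge of $E$.
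\end{lemma}

\begin{proof}
The boundary of $S$ has bounded length. By (4), its components are planar surfaces or punctured M\"obius bands. So $S$ can be cut into boundedly many polygons without adding vertices. This gives a bounded cell structure on $E\cup P$, which extends over the balls of $V$. To extend it over the solid tori, we must choose the cuts so that their meridians are bounded.

Let $S'$ be a component of $S$ with nontrivial image in $G$. Capping its null-homotopic boundary curves gives an annulus or a M\"obius band. Thus the image is generated by an element $w$, and $w$ or $w^2$ is represented by a boundary curve. The \emph{drift} of a lifted path is the distance between the projections of its ends to the axis of $w$ in $\HH^3$. Choose an arc $\alpha\subset S'$ that crosses the annulus or M\"obius band. In the annulus case, Dehn twists change its signed drift by the translation length of $w$, so we can make the drift bounded. In the M\"obius case, $\alpha$ closes up along the boundary to a core curve, so its drift is already bounded. Include these arcs among the cuts.

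Let $V'$ be a solid torus of $V$. Every loop in $\partial V'$ is homotopic in $\partial V'$ into the graph formed by edges of $E$ and copies of the arcs $\alpha$. All these edges have bounded drift along the axis of the core of $V'$. So $H_1(\partial V')$ is generated by bounded edge cycles whose images in $\pi_1(V')\cong\mathbb Z$ are bounded. The meridian generates the kernel of this map, so it is a bounded combination of these cycles. Add a meridian disk and a 3-cell.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:carrier}]
Split $\F$ along the singular leaves, the leaves of $C$, and one more leaf. Make the resulting lamination $\Lambda$ transverse to $\tau$ and disjoint from $C$.

\smallskip\noindent\emph{Step 1: Normalizing.}
We recall the isotopies of \cite{Br}. Disk replacements make $\Lambda$ meet a given tetrahedron in disks, and they only delete components of its intersection with the other tetrahedra. Pushes across edges then make these disks normal. Neither move creates a point of $\Lambda\cap\tau^1$. Both fix the points that survive, and every normal disk whose vertices survive. They are supported away from $C$, since no component of $C$ lies in a ball.

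Normalize the tetrahedra in cyclic order, forever. A point of $\Lambda\cap\tau^1$ is \emph{stable} if it is never deleted, and a normal disk is stable if its vertices are. A leaf of $\wt\Lambda$ meets the edges of a lifted tetrahedron in a finite set, which can only decrease. Hence each stable point eventually lies on a stable normal disk in every adjacent tetrahedron.

Divide the initial intersection with each edge into efficient pieces. At every stage, the survivors of a piece form an interval in that piece: a leaf that separates two survivors must still cross the edge between them. By compactness, a piece either disappears at a finite stage or contains a nonempty closed interval of stable points. Consider the segments of an edge between consecutive stable intervals, and between a stable interval and a vertex. Call such a segment a \emph{wall} unless it eventually becomes a single efficient gap. At a late stage, the edges are divided into walls, each containing at most two pieces, and efficient arcs. The number of walls is finite, but we do not bound it.

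\smallskip\noindent\emph{Step 2: Cutting at the walls.}
Let $\Sigma_0$ be the union of the stable normal disks having a vertex at an end of a wall. We claim that $\partial\Sigma_0$ has bounded length. These disks cut a tetrahedron $\sigma$ into prisms and at most six other blocks, and at most ten of the disks border the other blocks.

Any remaining disk $d$ is the base of a prism with a wall $W$ as a vertical edge. Let $W'$ be another vertical edge. Whenever $\Lambda$ is normal in $\sigma$, the two edges meet the same sequence of leaves. A stable point in the interior of $W'$ would lie on a stable disk meeting the interior of $W$, so there is none. If $W'$ eventually became a single efficient gap, so would $W$. Therefore $W'$ is a wall. All vertices of $d$ are thus ends of walls, and $d$ lies in the interior of $\Sigma_0$. This proves the claim.

A null-homotopic boundary curve of $\Sigma_0$ bounds a disk in its leaf. This disk meets $\tau^1$ in a finite decreasing set, so it is eventually made of stable normal disks. Add all such disks to obtain a surface $\Sigma$, and stop the process at a late stage. The components of $\Sigma$ are disks and $\pi_1$-injective annuli and M\"obius bands, and $\partial\Sigma$ is bounded.

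Split the leaves containing $\Sigma$ if they are not already boundary leaves. Push $\Sigma$ into the complement of $\Lambda$, and let $V$ be a thin neighborhood of it. Cut the tetrahedra along $V$. Let $E$ consist of the blocks that are not prisms, together with the prisms that touch them or $\partial\Sigma$. The other prisms form an $I$-bundle $P$.

Lemma \ref{lem:recell} gives a bounded cell decomposition in which each edge has at most two efficient pieces. Subdivide it to a simplicial triangulation $\tau'$ of bounded size, drawing each new edge alongside a bounded path of old edges. Every edge of $\tau'$ then has boundedly many pieces, and $C$ is still a subcomplex missing $\Lambda$.

\smallskip\noindent\emph{Step 3: The branched surface.}
Use disk replacements, once for each tetrahedron, to make $\Lambda$ meet every tetrahedron of $\tau'$ in disks. The number of pieces does not increase. Each disk meets each piece at most once. Sort the disks by the cyclic sequence of pieces and faces visited by their boundaries. There are boundedly many classes. Two disks in one class are parallel, and all disks between them belong to that class. The prisms between the outermost disks of the classes form a neighborhood $N(B)$ of a branched surface of bounded size. It fully carries $\Lambda$, misses $C$, and has efficient fibers.

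\smallskip\noindent\emph{Step 4: The complementary regions.}
Let $U$ be a closed complementary region of $\Lambda$. Then $U\cap N(B)$ is an $I$-bundle containing the ends of $U$. Each of its vertical boundary annuli either is $\pi_1$-injective or cuts a ball off $U$. Delete from $N(B)$ the parts of the bundle that lie in these balls.

The remaining bundle extends over those balls that it still touches, and is then $\pi_1$-injective. Its vertical boundary consists of essential annuli with efficient fibers. Such annuli are isotopic to vertical ones in the $I$-bundle $U$, or in the interstices of the polygon bundle $U$. Thus the fibration extends over all of $U$, except for one solid torus gut when $U$ is singular. Collapse these fibers, and collapse each gut to a pronged neighborhood of its core. This recovers $\F$ up to isotopy, and turns the complementary regions of $N(B)$ into the plates of a carrier. The regions containing $C$ become anchored plates.

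It remains to bound the size after the deletion. The complementary regions are now balls and $\pi_1$-injective solid tori, whose horizontal boundaries are disks and essential annuli. The surface along which we cut has bounded boundary, so all but boundedly many prisms of the new $N(B)$ fit into an $I$-bundle. A second application of Lemma \ref{lem:recell} finishes the proof.
\end{proof}

\section{Sliding Bubbles}\label{sec:slide}

Let $D$ be a bubble in a carrier of bounded size, and put $Z_0=Z\setminus D$. A \emph{line} is a leaf of $\I$ in $M\setminus Z_0$, so lines may pass through $D$. A \emph{slide} is a continuous family of plates $D_s$, disjoint from $Z_0$ and with $D_0=D$, in which each point of $D$ moves monotonically along its line.

Since $D$ lifts to $\wt M$, it has no holonomy and can be slid a little in either direction. A slide extends to an ambient isotopy along $\I$, so the carriers $Z_0\cup D_s$ all have the same branched surface.

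\begin{lemma}\label{lem:contact}
Suppose that $Z_0$ can be enlarged to meet some $D_s$, while keeping the size bounded and creating no bubbles. Then there is a carrier of bounded size with fewer bubbles.
\end{lemma}

\begin{proof}
Slide $D$ in the enlarged carrier until it first touches another plate. The branched surface does not change until then. At that moment two plates merge, and we delete the sectors whose fibers have shrunk to points.
\end{proof}

\begin{definition}
The bubble $D$ is \emph{free} if it has a slide in which every point traverses its entire lifted line, and every finite end of these lines lies on an anchored plate. In this case we write $\Omega=\bigcup_sD_s$.
\end{definition}

\begin{lemma}\label{lem:free}
Given a carrier of bounded size, there is another that either has fewer bubbles, or has the same number of bubbles, all of them free.
\end{lemma}

\begin{proof}
Take a maximal slide $D_s$, $0\le s<1$, of a bubble in one direction, and work with a lift $\wt D_s$. Let $K$ be the ray in the leaf space that it traverses. Each triangle $\sigma$ on the forward side of $\wt D_s$ is the near end of a prism of fibers. Call $\sigma$ \emph{chasing} if the near end eventually passes every position of the far end.

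If $\sigma$ is chasing, then the far end lies on a translate $g\wt D_s$, and $g$ maps $K$ onto a proper terminal subray. Call such a $g$ a chasing element. A nonempty product of chasing elements also shortens $K$, so it is nontrivial.

If $\sigma$ is not chasing, it stays in a compact prism and converges to a triangle $\sigma^+$ in a leaf. For $s$ near $1$, this triangle lies in the prism over $\sigma$ at time $s$. Let $Z^+$ be the union of the images in $M$ of these boundedly many limit triangles.

If no triangle is chasing, then $D_s$ converges. By maximality the limit touches $Z_0$ or touches itself, and in the second case it contains a loop that is nontrivial in $G$. Replacing $D$ by the limit reduces the number of bubbles.

Now suppose that some triangle is chasing. The trajectory of a point in a chasing triangle eventually coincides with that of the far end of its fiber, which lies on a translate of $\wt D$. Repeat this for as long as we land in chasing triangles. Either we stop, and the trajectory converges to a point over $Z^+$, or the trajectory crosses infinitely many lifts of $D$ and is an infinite half-line.

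We claim that every component of $Z^+$ is anchored. Start at a limit triangle $\sigma^+$. Adjacent nonchasing triangles have adjacent limits. Since $D$ is connected, we can move through them to a point that also lies in a chasing triangle. Its trajectory converges, so the repetition above stops. Hence $\sigma^+$ is connected, within the lift of $Z^+$, to some $h\sigma_1^+$, where $h$ is a nonempty product of chasing elements. Continue from $h\sigma_1^+$. Eventually we reach two translates of the same limit triangle that differ by a conjugate of such a product. So the component has nontrivial stabilizer, proving the claim.

Take $s$ near $1$ and add $Z^+$ to $Z_0$. This keeps the size bounded and creates no bubbles. In the new carrier, repeat the construction in the backward direction. If an added plate meets the slide, Lemma \ref{lem:contact} applies. Otherwise $D$ is free.

Treat the bubbles in turn. A later slide cannot enter the set $\Omega$ of an earlier bubble, because the lines of $\Omega$ end only on anchored plates. If a later added plate meets $\Omega$, we apply Lemma \ref{lem:contact}. Otherwise the earlier bubble remains free.
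\end{proof}

\begin{lemma}\label{lem:frontier}
Let $D$ be free, and let $q$ be a frontier point of $\Omega$ within a leaf. Then $q\in\Omega$, and its line lies in one fiber of $N(B)$ and has both ends on anchored plates. If no line of $\Omega$ has two finite ends, then $\Omega=M$ and $D$ is the only plate.
\end{lemma}

\begin{proof}
The set $\Omega$ is the union of the closed prisms adjacent to $D$, with their anchored ends removed. So it meets each leaf in a closed set. If the line of $q$ met the interior of $D$, so would all nearby lines, and $q$ would not be a frontier point. Hence this line crosses the interior of no plate, and lies in one fiber. If there are no frontier points, then $\Omega$ is a union of leaves with nonempty interior, so it is everything by minimality.
\end{proof}

\section{Uniform Geometry of Leaves}\label{sec:leaves}

In this section and the next, we fix a carrier of bounded size all of whose bubbles, if any, are free. Let $\Lambda$ be the lamination obtained by splitting the leaves that contain plates. Its leaves inherit triangulations and combinatorial metrics from $B$, and the leaves of $\wt\Lambda$ embed in $\wt B$. Let $Z_r$ be the $r$-neighborhood of $Z$ in the leaves, and $B_r$ the corresponding splitting of $B$.

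\begin{lemma}\label{lem:torus}
For each torus $T$ carried by $B$, there is a number $r(T)$, computable from $B$ and $T$, such that $B_{r(T)}$ does not carry $T$.
\end{lemma}

\begin{proof}
Suppose that $T$ is transverse to $\I$ and disjoint from $Z_r$. Choose a point of $T$ on a leaf $\ell$ that contains no plate. A path in $T$ from this point, of length less than $r$, projects to $\ell$ along arcs of $\I$ that miss $Z$. Indeed, a plate coming between the two paths could be followed back to the starting point, forcing $Z_r$ to meet $T$ or $\ell$. Loops that are trivial in $G$ project to loops.

If $\pi_1(T)$ had trivial image in $G$, then for $r$ large in terms of the size of $T$, the leaf $\ell$ would be compact. So $T$ does not lie in a ball, and it bounds a $\pi_1$-injective solid torus $V$. Take $r$ larger also than the length of a meridian through our point. This length can be computed using the word problem.

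The meridian is then homotopic in $M\setminus Z$ to a null-homotopic loop of $\ell$. An anchored plate in $V$ would contain a loop lifting to a proper line that links a lift of the meridian. This line would have to meet the corresponding lift of $\ell$, which is impossible. So all plates in $V$ are bubbles.

Since $\pi_1(T)\to\pi_1(V)$ is onto, we can orient $\I$ on $V$ to point outward along $T$. Backward half-lines then stay in $V$. Fibers are compact, so $V$ contains a bubble $D$. Since $D$ is free and $V$ contains no anchored plate, every line through $D$ is infinite in the backward direction. By Lemma \ref{lem:frontier}, $D$ is the only plate. The closure of $M\setminus V$ is therefore an $I$-bundle with boundary $T$, which is impossible in a hyperbolic manifold.
\end{proof}

\begin{proposition}\label{prop:nosurface}
For some bounded $r$, the branched surface $B_r$ carries no closed surface.
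\end{proposition}

\begin{proof}
Let $S$ be a closed surface carried by $B$. Flowing for a short time and projecting back along $\I$ gives a map $S\to S$ that is homotopic to the identity and has no fixed point. So $\chi(S)=0$. Thus $B$ has the following two properties.
\begin{enumerate}
\item The Euler characteristic vanishes on all nonnegative solutions of the branch equations.
\item Each complementary region is an $I$-bundle, or a $\pi_1$-injective solid torus gut with at least three prongs and with $I$-bundles attached along its interstitial annuli.
\end{enumerate}
The first is decidable by linear programming, and the second by the algorithms for Haken manifolds with boundary pattern \cite[Chapter 6]{Mat}.

Now consider any branched surface in $M$ with these properties. Prune its splitting tree at every vertex of depth $r$ that carries a torus $T$ of weight at most $r$ with $r(T)\le r$. By Lemma \ref{lem:torus}, the branch coming from our carrier survives.

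Let $\lambda$ be the lamination of any infinite branch of the pruned tree. A compact leaf of $\lambda$ would be a torus by (1), since $M$ contains no Klein bottle. It would be carried at every depth, which the pruning forbids. The complementary regions of $\lambda$ are obtained from those in (2) by attaching $I$-bundles, so they are irreducible, with incompressible and end-incompressible boundary. Hence $\lambda$ is essential.

Suppose that every splitting on this branch carries a closed surface. A diagonal limit of the normalized weights is a transverse invariant measure on $\lambda$ with Euler characteristic zero. Its support is fully carried by an essential branched surface. Rational approximations to the measure then give incompressible tori \cite{FO,GO}, a contradiction. So every infinite branch reaches a splitting that carries no closed surface. This is decidable, and a search bounds the depth.
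\end{proof}

\begin{corollary}\label{cor:hyperbolic}
There is a bounded $c$ such that $\operatorname{area}(Y)\le c\operatorname{length}(\partial Y)$ for every finite union $Y$ of triangles in a leaf of $\Lambda$ or $\wt\Lambda$. The leaves of $\wt\Lambda$ are quasi-isometric to $\HH^2$ with bounded constants.
\end{corollary}

\begin{proof}
The branch equations $Aw=0$ of $B_r$ have no nonzero nonnegative solution. So $\|w\|\le c'\|Aw\|$ for all $w\ge0$, with $c'$ computable. Apply this to the weights of $Y$.

Give a leaf of $\wt\Lambda$ the conformal structure in which all triangles are equilateral. Valences are bounded, so the isoperimetric inequality bounds the capacity of each triangle from below. Thus the leaf is conformally a disk, and the hyperbolic diameters of the triangles have a computable lower bound. They also have a computable upper bound, because each triangle is surrounded by an annulus of definite modulus. By the Koebe distortion theorem, each triangle contains a hyperbolic disk of definite radius. Hence uniformization is the required quasi-isometry.
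\end{proof}

The map from a leaf to $\wt M$ does not increase distances, so (Q) also holds for paths in leaves. In particular, each side of a lifted anchored plate is at bounded Hausdorff distance from a geodesic ending at $\xi$.

\section{The Direction of the Flow}\label{sec:markers}

Let $X$ be the set of vertices of the leaves of $\Lambda$. It is a finite union of ordered Cantor sets, one over each vertex of $B$. An \emph{interval} is a nonempty clopen order interval in one of them. We use the same letters for lifts, and write $\ell_x$ for the leaf of $\wt\Lambda$ through $x$. An interval \emph{follows} an edge path in $B$ if the path lifts to the leaves from each of its points. Holonomy along the path then maps it monotonically onto another interval.

Each gap of $X$ corresponds to a point in a split leaf. Its \emph{depth} is the distance from that point to $Z$. An interval is \emph{$r$-thin} if it contains no gap of depth at most $r$. The maximal $r$-thin intervals form a partition $\PP_r$ of $X$, whose cardinality has a bound computable from $t$ and $r$. The leaves through an $r$-thin interval have the same $r$-ball in $\wt B$. Holonomy along a path of length $k\le r$ takes it to an $(r-k)$-thin interval.

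\begin{definition}
A \emph{marker} for an interval $J$ is a ray in $B$ followed by $J$, whose lifts are quasigeodesics in the leaves, and along which the images of $J$ are eventually $r$-thin for every $r$.
\end{definition}

\begin{lemma}\label{lem:marker}
Given a marker for $J$, there is an unstable arc in $\Orb$ that crosses every leaf through $J$, meeting it in the orbit at which the marker ends. In particular, a marker never ends at $\xi$.
\end{lemma}

\begin{proof}
Fix $x\in J$. The marker stays at finite distance in $\ell_x$ from a forward or backward orbit ray. Far out, thinness lets us carry the images of $J$ to this orbit. Their diameters tend to zero, because the split leaves are dense. They do not straddle a stable prong near a singular orbit, because that would give a gap of small depth. So they lie in product neighborhoods, and all their leaves meet the local unstable leaf of the orbit, in an arc whose length tends to zero. Unstable arcs expand in forward time, so the ray is a backward ray. All the orbits in the arc are backward asymptotic to it, and therefore end where the marker does.
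\end{proof}

A \emph{horseshoe} consists of intervals $J_0\subset J$ and loops $a,b$ in $B$ followed by $J$, such that $a(J)$, $b(J)$ and $J_0$ are disjoint subintervals of $J$.

A lifted fiber meets each leaf at most once, so holonomies along loops that are equal in $G$ agree on their common domain. Hence $a$ and $b$ are nontrivial and have no common positive power. The intervals $a^k(J_0)$ are disjoint, so they are eventually $r$-thin for every $r$. Thus $a^\infty$ is a marker for $J_0$, and so is $b^\infty$.

\begin{lemma}\label{lem:horseshoe}
There is a bounded $R$ such that every point of $X$ is within distance $R$, in its leaf, of the interval $J_0$ of some horseshoe. The loops of this horseshoe have length at most $R$, and $J$ and $J_0$ are unions of members of $\PP_R$.
\end{lemma}

\begin{proof}
For a given $R$, the conclusion can be checked on a splitting of finite radius. By Proposition \ref{prop:nosurface} and a search, it suffices to prove that some $R$ works for each infinite branch passing through a splitting that carries no closed surface.

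For such a branch, let $X'$ be the inverse limit of its ordered finite sets $\PP_r$. The edges of $B$ act by monotone homeomorphisms between clopen intervals of $X'$. There is no invariant probability measure, since one would solve the branch equations. By compactness, it suffices to show that every minimal set $Y\subset X'$ meets the interval $J_0$ of a horseshoe.

Consider the random walk on $Y$ that chooses an oriented edge $e$ of $B$ uniformly, moves along it if possible, and otherwise stays put. Let $\nu$ be an ergodic stationary measure. It has no atoms, since the atoms of greatest mass would form a finite invariant set.

Let $\rho_e$ be the Radon--Nikodym derivative of the holonomy of $e$, extended by $1$ off its domain. Stationarity says that the average of the $\rho_e$ is $1$. In particular, they are essentially bounded. Since $\nu$ is not invariant, Jensen's inequality gives
\[
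\sum_e\int\log\rho_e\,d\nu<0 .
\]
For $x$ in the domain of $e$, let $\rho_e^\eta(x)$ be the supremum of $\nu(eJ)/\nu(J)$ over intervals $J\ni x$ in that domain with $0<\nu(J)<\eta$. Put $\rho_e^\eta=1$ elsewhere. By Lebesgue differentiation, the inequality still holds for $\rho_e^\eta$ when $\eta$ is small.

Let $(x_k)$ be a typical trajectory. By the ergodic theorem, the product of the $\rho^\eta_e$ over its first $k$ steps is $O(\exp(-2\epsilon k))$ for some $\epsilon>0$. By the Borel--Cantelli lemma, the measure between $x_k$ and either end of its member of $\PP_0$ is at least a positive constant times $\exp(-\epsilon k)$. It follows by induction that a sufficiently small interval $J\ni x_0$ follows the whole trajectory, and that the measures of its images tend to zero.

Choose three disjoint subintervals $J_0,J_1,J_2\subset J$ of positive measure. The trajectory visits the middle third of $J_1$, in the sense of measure, at arbitrarily late times. This gives a loop $a$ with $a(J)\subset J_1$. In the same way we find $b$ with $b(J)\subset J_2$.
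\end{proof}

We write $(u\cdot v)_x$ for the Gromov product in a leaf, and $[x,u)$ for a geodesic ray.

\begin{proposition}\label{prop:product}
There is a bounded $\kappa$ with the following property. Given $n$, one can compute $r$ such that, for every $r$-thin interval $I$ and all $x,y\in I$:
\begin{enumerate}
\item The first $n$ steps of $[x,\xi)$, copied to $\ell_y$, lie within $\kappa$ of $[y,\xi)$.
\item If $u$ is an orbit of $\ell_x$ with $(u\cdot\xi)_x\le n$, then an unstable arc through $u$ crosses all leaves through $I$. If it meets $\ell_y$ in $u'$, then the first $n$ steps of $[x,u)$, copied to $\ell_y$, lie within $\kappa$ of $[y,u')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N$ much larger than $n$, and $r\ge N+2R$. Consider all paths $c$ of length at most $N+R$ that take a point of $I$ into the interval $J_0$ of a horseshoe from Lemma \ref{lem:horseshoe}. By thinness, $c$ takes all of $I$ into $J_0$. So $ca^\infty$ and $cb^\infty$ are markers for $I$.

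Any geodesic of length $N$ from $y$ extends to such a path $c$. By (Q), at least one of $a^\infty$ and $b^\infty$ turns back toward $y$ by only a bounded amount. Hence the endpoints of our markers are $\epsilon$-dense in the visual circle of $\ell_y$ at $y$. Here $\epsilon$ is independent of $y$, and tends to zero at a computable rate as $N$ grows.

By Lemma \ref{lem:marker}, these markers determine disjoint unstable arcs $U_1,\dots,U_k$ that cross all leaves through $I$. Being disjoint, they cross all these leaves in the same order. They divide each visual circle into arcs of size at most $2\epsilon$, and in every leaf, $\xi$ lies in the arc between $U_k$ and $U_1$. If $\epsilon$ is small in terms of $n$, then $u$ does not lie in that arc. So $u$ lies in the rectangle between some $U_i$ and $U_{i+1}$. This gives the unstable arc in (2).

In every leaf through $I$, the point $\xi$ is now within $2\epsilon$ of $U_1$, and $u'$ is within $2\epsilon$ of $U_i$. The markers are quasigeodesics with constants computable from $t$ and $N$. So a ball of computable radius determines the first $n$ steps toward their endpoints, up to an error depending only on the hyperbolicity constant. Take $r$ larger than this radius.
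\end{proof}

Fix a large bounded $m$, and let $r_0$ be given by Proposition \ref{prop:product} for $n=m$. For each $I\in\PP_{r_0}$, choose a geodesic of length $m$ from a point of $I$ toward $\xi$. Holonomy along these paths defines a map
\[
f\colon X\to X,
\]
which is monotone on each member of $\PP_{r_0}$. By hyperbolicity, the path traced by the $f$-orbit of $x$ is a quasigeodesic at bounded Hausdorff distance from $[x,\xi)$. Anchored plates follow geodesics ending at $\xi$. So, for $m$ large enough, there is a bounded $\kappa_1$ such that:
\begin{itemize}
\item[($*$)] If $x$ is within $d$ of an anchored plate, then $f(x)$ is within $\max(d-m/2,\kappa_1)$ of that plate.
\end{itemize}

\begin{lemma}\label{lem:noperiodic}
There is no interval $J$ such that $f^k(J)=J$ for some $k\ge1$ and all the $f^i(J)$ are $r_0$-thin.
\end{lemma}

\begin{proof}
All points of such a $J$ would follow one periodic ray to $\xi$, and $f^{2k}$ would be increasing on $J$. If it were the identity, uncountably many leaves would contain essential loops. Otherwise some subinterval has disjoint iterates. The ray is then a marker for this subinterval, contradicting Lemma \ref{lem:marker}.
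\end{proof}

We also need a consequence of minimality. Given a point $z$ in a leaf, the points $p$ for which $[p,\xi)$ passes within a suitable bounded distance of $z$ include a half-plane. We call this set the \emph{shadow} of $z$. It contains arbitrarily large balls, so its image meets every nonempty open subset of $\Lambda$.

\begin{proposition}\label{prop:anchored}
The flow $\varphi$ has a carrier of bounded size with no bubbles.
\end{proposition}

\begin{proof}
The carrier of Proposition \ref{prop:carrier} has boundedly many bubbles, so it suffices to reduce their number while keeping the size bounded. By Lemma \ref{lem:free}, we may assume that all bubbles are free. Let $D$ be one of them.

If $D$ is the only plate, then $\Omega=M$. For a horseshoe, the increasing map $a^2\colon J\to J$ has a fixed point. This gives an essential loop of bounded length in a leaf. Add it as a plate and apply Lemma \ref{lem:contact}.

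Otherwise, by Lemma \ref{lem:contact}, it suffices to join $Z_0$ to $\Omega$ by a leaf path of bounded length. Suppose that there is no such path of length at most $\rho$, where $\rho$ is a bounded number to be chosen.

Let $c$ be a leaf path of length at most $\rho$ that starts at a frontier point $q$ of $\Omega$ and otherwise avoids $\Omega$. By Lemma \ref{lem:frontier}, the line of $q$ is an interval $J$ with anchored ends. Carry $J$ along $c$. Its interior cannot meet $Z_0$, by our assumption. So its interior lies in a line, and this line is outside $\Omega$ because it contains a point of $c$. In particular it misses $D$. Thus $J$ follows $c$. Applying this to extensions of $c$, we see that the image of $J$ is $r_0$-thin whenever $c$ has length less than $\rho-r_0$ and ends farther than $r_0$ from $\Omega$.

Choose a bounded $d_0$ exceeding the sum of $r_0$, $m$, and the distance between $f$-orbits and their geodesic rays. Suppose that $x$ is at distance $d_0$ from $\Omega$, and that the first $N$ steps of $[x,\xi)$ stay at least this far away. Carry an interval $J$ as above along a shortest path from $\Omega$ to $x$, and then along the $f$-orbit of $x$.

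For a number of iterates proportional to $N$, its images are $r_0$-thin, provided that $\rho$ is large in terms of $N$. By ($*$), their ends stay within a bounded distance, independent of $N$, of anchored plates. There are boundedly many such intervals, and by Lemma \ref{lem:noperiodic} none occurs twice. This is a contradiction for some bounded $N$.

Therefore every ray $[p,\xi)$ with $p\in\Omega$ stays within $d_0+N$ of $\Omega$. The shadow of a point of $Z_0$ contains such a $p$. So $Z_0$ comes within a bounded distance of $\Omega$, and the bound does not depend on $\rho$. Taking $\rho$ larger gives a contradiction.
\end{proof}

\section{Bounded Veering Presentations}\label{sec:proof}

Fix a carrier of bounded size with no bubbles, and apply Sections \ref{sec:leaves} and \ref{sec:markers} to it. Let $r_1=\max(r_0,\kappa_1)+1$. For $r\ge r_1$, the ends of a member of $\PP_r$ lie within $r$ of anchored plates. By ($*$), so do their images. Hence $f$ is \emph{Markov}: it maps each member of $\PP_r$ onto a union of members.

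\begin{lemma}\label{lem:minimal}
If $r\ge r_1$ is bounded and $J\in\PP_r$, then every point of $X$ is within bounded distance of $J$ in its leaf.
\end{lemma}

\begin{proof}
By the Markov property, every point of $\bigcup_kf^k(J)$ lies in $f^k(J)$ for some $k\le|\PP_r|$. So it is within $m|\PP_r|$ of $J$. The shadow of any $x\in X$ contains a point of $J$, and the $f$-orbit of that point passes within bounded distance of $x$.
\end{proof}

Let $[u,v]\subset\Orb$ be a segment of orbits in a leaf of $\wt\Lambda$. A \emph{center} of the segment is a vertex within $\kappa$ of all three sides of the ideal triangle $(u,v,\xi)$. We take $\kappa$ large enough that centers exist. Any two centers of a segment are a bounded distance apart.

By Proposition \ref{prop:product}, we can fix a bounded $r\ge r_1$ with the following property. If $x$ is a center of $[u,v]$ and $I\in\PP_r$ contains $x$, then the unstable arcs through $[u,v]$ cross all leaves through $I$. They sweep out a compact rectangle $Q=[u,v]\times I$. Moreover, every $y\in I$ is within bounded distance of the centers of $Q\cap\ell_y$. We call $Q$ a \emph{standard rectangle} for $[u,v]$.

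\begin{lemma}\label{lem:orbits}
There is a set $L$ of boundedly many closed orbits, each with an essential loop of bounded length in its stable leaf, such that every standard rectangle contains a point of $\wt L$ off its unstable sides.
\end{lemma}

\begin{proof}
Let $Q$ be a standard rectangle with center $x$, and let $w$ be the visual midpoint of $[u,v]$ as seen from $x$. There is a bounded $\kappa_2$ such that the $f$-orbit of every point sufficiently far out in the direction of $w$ passes within $\kappa_2$ of $x$. Put $r'=r+\kappa_2$, and let $J\in\PP_{r'}$ contain $x$.

By Lemma \ref{lem:minimal}, some translate $gJ$ contains a point $q\in\ell_x$ within bounded distance of the point $N$ steps along $[x,w)$. Here $N$ is a large bounded number, chosen after all the other constants. Then $f^k(q)$ is within $\kappa_2$ of $x$ for some $k$ comparable to $N/m$. Let $c$ be the path that goes from $x$ to $f^k(q)$, and then backward along the $f$-orbit to $q$.

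The first part of $c$ takes $J$ into one member of $\PP_r$. By the Markov property, $J$ follows the rest of $c$ as well. By ($*$), a gap of depth $d$ in $c(J)$ comes from a gap of $J$ of depth at most
\[
\max(d-km/2,\kappa_1)+\kappa_2 .
\]
Gaps of $J$ have depth greater than $r'>\kappa_1+\kappa_2$. So for $N$ large, holonomy along $c$ strictly increases depth. In particular $c(J)$ is $r'$-thin, and hence lies in $gJ$. Viewing $c$ as a loop in $B$, we conclude that $J$ follows $c^\infty$ and that its images become arbitrarily thin.

Each lift of $c^\infty$ consists of long reversed $f$-orbits separated by paths of length at most $\kappa_2$. A Busemann function at $\xi$ therefore increases along it at a definite rate, so it is a quasigeodesic with constants independent of $N$. Thus $c^\infty$ is a marker for $J$. In $\ell_x$ it passes through $q$, so for $N$ large it ends strictly between $u$ and $v$. By Lemma \ref{lem:marker}, it determines an unstable arc in $Q$ that misses the unstable sides.

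The increasing map $c^2\colon J\to J$ has a fixed point $y$. In $\ell_y$ the marker is periodic and does not end at $\xi$, so it ends at the lifted closed orbit of that leaf. This orbit lies on our unstable arc. There are boundedly many pairs $(J,c)$, and we choose one fixed point for each.
\end{proof}

Add the singular orbits and the components of $C$ to $L$. Their leaves contain anchored plates, so the conclusions of Lemma \ref{lem:orbits} still hold.

\begin{proposition}\label{prop:edges}
The flow has no perfect fits relative to $L$, and there are boundedly many $G$-orbits of edge rectangles.
\end{proposition}

\begin{proof}
Let $H$ be an edge rectangle, or a perfect fit rectangle whose interior misses $\wt L$. Call its stable segments \emph{levels}, indexed by $s\in[0,1]$, and omit level $1$ in the second case. Choose a standard rectangle for each level. At levels $0$ and $1$, use the leaves $\ell_0$ and $\ell_1$ of $\wt\Lambda$ that face $H$.

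Each chosen rectangle meets $H$ in a strip of full width. By Lemma \ref{lem:orbits}, it cannot lie strictly between levels $0$ and $1$. If it reaches level $0$, then its interval $I$ meets $\ell_0$ within bounded distance of a center of level $0$, which leaves finitely many possibilities. The same holds for level $1$.

If $H$ is a perfect fit rectangle, no compact rectangle of full width can reach level $1$. So $H$ is covered by finitely many compact rectangles, contradicting properness. This proves the first statement.

Now let $H$ be an edge rectangle. It is covered by finitely many closed strips, each reaching level $0$ or level $1$. So some strip reaching level $0$ shares a level with some strip reaching level $1$. The centers of all levels of a standard rectangle lie within bounded distance of one vertex of $\wt B$.

The two strips may meet their shared level from opposite sides of a split leaf. These two sides have the same triangulation on their common leaf or half-leaf, except on the plates. The plates have bounded size and lie in a bounded neighborhood of the axis. So the two sides are identified by a quasi-isometry with bounded constants, which moves points a bounded distance in $\wt M$. Their centers are therefore a bounded distance apart. In all cases, the centers of levels $0$ and $1$ are a bounded distance apart in $\wt M$.

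Choose an essential loop of bounded length in each leaf of $\Lambda$ that comes from $L$. A corner of $H$ in $\wt L$ lies on level $0$, so the lifted loop in $\ell_0$ has the same ends as one side of the ideal triangle of that level. By (Q), it passes within bounded distance of the center. The same holds at level $1$. Thus $H$ is determined by two lifts of our loops that come within bounded distance of each other. There are boundedly many such pairs up to the action of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{prop:edges} and Theorem \ref{thm:corr}, the veering triangulation $\V$ of $M\setminus L$ has boundedly many edges. It has as many tetrahedra as edges. It remains to bound the meridians.

Add neighborhoods of the short loops in the leaves of $L$ to the carrier. Then add the compact components of the complement of the plates in these leaves. These have bounded area by Corollary \ref{cor:hyperbolic}, so the size stays bounded. Each leaf of $L$ now contains a plate that is isotopic in the leaf to a regular neighborhood of the closed orbit. Distinct orbits of $L$ lie in distinct leaves. So $L$ is isotopic to the union of the cores of some solid torus components of $M\setminus B$. Its exterior therefore has a triangulation of bounded size with bounded meridians.

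From this triangulation we can compute the cusp shapes, and so bound the normalized Euclidean lengths of the meridians. By Mostow--Prasad rigidity, $\V$ gives the same cusp shapes. Computing them from $\V$ turns this into a bound on the combinatorial lengths of the meridians in its cusp triangulations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
List all transverse veering triangulations with filling slopes of total size at most $\Phi(t)$. Keep those for which every slope meets the ladderpole curves at least twice and the filling is homeomorphic to $M$. By Theorem \ref{thm:corr}, each presents a flow on $M$. By Theorem \ref{B}, every flow appears.

A flow in the list is Anosov exactly when all its intersection numbers are $2$. In general, its singular set is the union of the cores with intersection number at least $3$. This link can be compared with a given one by solving the homeomorphism problem for link exteriors with marked meridians \cite{Mat}.
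\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:veering}]
Let $N$ be the given manifold. On each cusp, find two slopes at distance at least $3$ in the Farey graph, such that every filling along a choice of these slopes is hyperbolic. A search succeeds by Thurston's Dehn surgery theorem. Triangulate each of these fillings with its cores $C$ in the 1-skeleton.

Any slope on a cusp meets one of our two slopes at least twice. So by Theorem \ref{thm:corr}, every transverse veering triangulation of $N$ comes from a flow on one of our fillings that has no perfect fits relative to $C$. By Theorem \ref{B}, this flow has a presentation in a computable finite list, with $C$ as a sublink.

For each presentation in the list, consider every nonempty sublink containing the singular orbits. Hall's algorithm for flows with marked orbits \cite{Hall25} decides whether there are perfect fits relative to this sublink, and constructs the veering triangulation if there are none. Keep the triangulations whose underlying manifold is $N$.
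\end{proof}

\section{Further Questions}

The searches in Proposition \ref{prop:nosurface} and Lemma \ref{lem:horseshoe} are repeated once for each bubble, and we have no estimate for their depth. The efficiency asked for in \cite[\S5]{Li} therefore does not follow from our argument.

\begin{question}
How fast must $\Phi$ grow? Can it be taken to be exponential, or even polynomial?
\end{question}

Hyperbolicity of $M$ is used to control twisting in Lemma \ref{lem:recell}, to exclude tori in Section \ref{sec:leaves}, and through (Q). In a toroidal manifold, one would also have to undo Dehn twists along essential tori.

\begin{question}
Does Theorem \ref{B}, with $C$ empty, hold for transitive pseudo-Anosov flows on all closed orientable 3-manifolds?
\end{question}

\begin{thebibliography}{BTZ26}

\bibitem[AL03]{AL} I. Agol and T. Li, \emph{An algorithm to detect laminar 3-manifolds}, Geom. Topol. 7 (2003), 287--309.

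\bibitem[AT22]{AT} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, arXiv:2201.02706.

\bibitem[BC26]{BC} J. Bowden and V. Colin, \emph{On the finiteness of Anosov flows on 3-manifolds via contact geometry}, arXiv:2609.03700.

\bibitem[BM20]{BM24} T. Barthelm\'e and K. Mann, \emph{Orbit equivalences of $\mathbb R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix written with J. Bowden, arXiv:2012.11811.

\bibitem[BM25]{BMbook} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[Bri95]{Br} M. Brittenham, \emph{Essential laminations and Haken normal form}, Pacific J. Math. 168 (1995), 217--234.

\bibitem[BTZ26]{BTZ} T. Barthelm\'e, C. C. Tsang and J. Zung, \emph{Finiteness of veering triangulations}, arXiv:2607.10398.

\bibitem[Cal07]{Cal} D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.

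\bibitem[CD03]{CD} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003), 149--204.

\bibitem[FO84]{FO} W. Floyd and U. Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology 23 (1984), 117--125.

\bibitem[Gab99]{Ga} D. Gabai, \emph{Essential laminations and Kneser normal form}, J. Differential Geom. 53 (1999), 517--574.

\bibitem[GL26]{GL} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem[GO89]{GO} D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. 130 (1989), 41--73.

\bibitem[Hal25]{Hall25} L. Hall, \emph{Recognising perfect fits}, arXiv:2501.00232.

\bibitem[Hal26]{Hall26} L. Hall, \emph{Three-manifolds that do not admit veering triangulations}, arXiv:2610.37057.

\bibitem[Kup19]{Ku} G. Kuperberg, \emph{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019), 189--241.

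\bibitem[Lac09]{La1} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. 2 (2009), 747--768.

\bibitem[Lac20]{La2} M. Lackenby, \emph{Algorithms in 3-manifold theory}, Surveys in Differential Geometry 25 (2020).

\bibitem[Li26]{Li} L. Q. Li, \emph{Finiteness of singular orbits of pseudo-Anosov flows}, arXiv:2608.11377.

\bibitem[LMT23]{LMT} M. Landry, Y. Minsky and S. Taylor, \emph{Flows, growth rates, and the veering polynomial}, Ergodic Theory Dynam. Systems 43 (2023), 3026--3107.

\bibitem[Man02]{Man} J. Manning, \emph{Algorithmic detection and description of hyperbolic structures on closed 3-manifolds with solvable word problem}, Geom. Topol. 6 (2002), 1--26.

\bibitem[Mat07]{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, second edition, Springer, 2007.

\bibitem[MM23]{MM} D. Malicet and E. Militon, \emph{Random actions of homeomorphisms of Cantor sets embedded in a line and Tits alternative}, arXiv:2304.08070.

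\bibitem[Mos92]{Mos} L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold, I}, Duke Math. J. 65 (1992), 449--500.

\bibitem[RSS03]{RSS} R. Roberts, J. Shareshian and M. Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003), 639--679.

\bibitem[Sch]{Sch} M. Schmalian, \emph{Obstructing Anosov flows on cusped 3-manifolds}, preprint.

\bibitem[Tsa23]{Ts} C. C. Tsang, \emph{Veering triangulations and pseudo-Anosov flows}, Ph.D. thesis, University of California, Berkeley, 2023.

\end{thebibliography}

\end{document}
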